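\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\K}{\mathbb K}
\newcommand{\PGL}{\operatorname{PGL}}

\begin{document}
\title[Exotic triangle buildings]{Exotic triangle buildings can be unimodular and can be locally classical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct random buildings of type $\tilde A_2$ whose law is invariant under change of the base vertex. For every finite projective plane there is one with this plane as its residues and with no nontrivial automorphism. Hence the space of triangle buildings carries a diffuse invariant probability measure. For every $R$ there is one whose balls of radius $R$ are all those of the Bruhat--Tits building of $\PGL_3(\mathbb Q_p)$, but which is not that building. Hence the Bruhat--Tits building is not local-to-global rigid, which settles the case left open by de la Salle and Tessera.
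\end{abstract}
\maketitle

\section{Introduction}

A \emph{complex} is a connected two-dimensional simplicial complex whose vertices have types $0,1,2$, adjacent vertices having different types. Its triangles are \emph{chambers}, and the link of a vertex is its \emph{residue}. Distances are measured in the 1-skeleton, and the \emph{ball} $B_n(v)$ is the full subcomplex on the vertices within distance $n$ of $v$. Isomorphisms may permute the types.

A \emph{triangle building} is a simply connected complex in which every residue is the incidence graph of a finite projective plane. By \cite{Tit}, these are the thick locally finite buildings of type $\tilde A_2$. The \emph{classical} ones are the Bruhat--Tits buildings $X(\K)$ of the groups $\PGL_3(\K)$, where $\K$ is a non-Archimedean local field, not necessarily commutative. The others are \emph{exotic}.

A random rooted complex $(Y,o)$ of constant valency is \emph{unimodular} if $(Y,o,o')$ and $(Y,o',o)$ have the same law, where $o'$ is a uniformly chosen neighbour of $o$. This is equivalent to the mass transport principle \cite[Proposition 2.2]{AL}. A vertex-transitive graph $X$ is \emph{local-to-global rigid} if, for some $R$, it covers every connected graph all of whose balls of radius $R$ are isomorphic to those of $X$. This notion is due to Benjamini and Georgakopoulos (cf.\ \cite{Geo}).

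Exotic buildings were constructed freely by Ronan \cite{Ron1}. Barr\'e and Pichot \cite{BP1,BP2} studied the space of all rooted triangle buildings, with a view to new measured equivalence relations with property (T). They proved that a Baire generic building has no nontrivial automorphism, and they found quasi-periodic buildings. Their work leaves open whether the space carries an invariant (that is, unimodular) probability measure without atoms. Cocompact lattices give only atomic measures. They are also scarce: the first one on a building with non-Desarguesian residues appeared in \cite{Rad}.

A second question is whether a classical building can be recognized from its balls. De la Salle and Tessera \cite{ST} proved that the building of $\PGL_d(\K)$ is local-to-global rigid if $d\ge4$ and $\K$ has characteristic $0$. They also proved that it is not rigid if $d\ge3$ and $\K$ has positive characteristic. Their positive result, like its extension to lattices in \cite{Esc}, excludes $d=3$. So the case of $X(\mathbb Q_p)$ remained undecided.

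As far as we know, neither question has been answered since. We answer both by one construction.

\begin{main}
\textup{(A)} Let $\Pi$ be a finite projective plane. There is a unimodular random triangle building in which every residue is the incidence graph of $\Pi$, and whose automorphism group is almost surely trivial. Its law has no atoms.

\textup{(B)} Let $\K$ be a non-Archimedean local field and $R\ge1$. There is a unimodular random triangle building in which every ball of radius $R$ is isomorphic to a ball of $X(\K)$, and which is almost surely not isomorphic to $X(\K)$. In particular, $X(\K)$ is not local-to-global rigid.
\end{main}

Our construction has a parallel in the classification of tilde and Petersen-type geometries by Ivanov and Shpectorov \cite{IS}. They separate the local data, an amalgam, from its simply connected completion. Their new geometries agree with known ones on all small residues, and arise by embedding the amalgam of small parabolics in a twisted way. We too keep the small pieces of a geometry and twist their gluing by elements which the pieces do not detect. But we do not ask for a group acting on the result. The twist can then be chosen afresh at every chamber, and if it is chosen uniformly, homogeneity survives in the form of unimodularity.

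The proof has two steps. In Sections 2--4 we describe all simply connected completions of an amalgam and put an invariant measure on them. In Sections 5 and 6 we examine the completions of two particular amalgams. Growing a complex sphere by sphere is a known method \cite{Ron1,BB,Wee}. The independence of the twists is modelled on two-dimensional lattice gauge theory, and the failure of Desargues' theorem in Section 6 on Moulton's plane \cite{Mou}.

\section{The amalgams}

Fix $q\ge2$. Let $\Lambda_0,\Lambda_1,\Lambda_2$ be finite connected bipartite graphs of valency $q+1$ and girth at least $6$, each with $2N$ vertices and $F=N(q+1)$ edges. Colour the two classes of $\Lambda_i$ by the two types other than $i$. The vertices of $\Lambda_i$ are called \emph{positions} and its edges \emph{flags}.

An \emph{amalgam} consists of standard Borel spaces $E_{ij}$ ($i\ne j$) with finite measures, whose elements are \emph{gluings}, and of a set of \emph{admissible} triples of gluings. All the data below are assumed measurable.

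A gluing $g\in E_{ij}$ has an \emph{origin} $s(g)$, which is a position of colour $j$ in $\Lambda_i$, and a \emph{terminus} $t(g)$, which is a position of colour $i$ in $\Lambda_j$. It induces a bijection $f\mapsto f^g$ from the flags on $s(g)$ to the flags on $t(g)$. There is a measure-preserving involution $g\mapsto g^{-1}$ between $E_{ij}$ and $E_{ji}$, which exchanges origin and terminus and inverts this bijection.

A triple $(g_{ij},g_{jk},g_{ki})$, with $\{i,j,k\}=\{0,1,2\}$, is \emph{closed} if there are flags $f_i,f_j,f_k$ which the three gluings carry cyclically to one another. Then $f_i=\{s(g_{ij}),t(g_{ki})\}$. Admissible triples must be closed, and admissibility must be invariant under cyclic shift and reversal. We impose two axioms.
\begin{itemize}
\item[(A1)] For any flags $f$ of $\Lambda_i$ and $f'$ of $\Lambda_j$, the set of $g\in E_{ij}$ with $f^g=f'$ has measure $1$.
\item[(A2)] There is $\tau>0$ such that, whenever $t(g_{ij})$ and $s(g_{jk})$ are adjacent, the set of $g_{ki}$ completing an admissible triple has measure $\tau$.
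\end{itemize}
By (A1), the gluings with a given origin form a set of measure $F$.

A complex is \emph{framed} if each directed edge $uv$, with $u$ of type $i$ and $v$ of type $j$, carries a gluing $g_{uv}=g_{vu}^{-1}\in E_{ij}$, and the following hold.
\begin{itemize}
\item[(F1)] For each $u$ of type $i$, the map $v\mapsto s(g_{uv})$ is an isomorphism of the residue of $u$ onto $\Lambda_i$.
\item[(F2)] The gluings round each chamber form an admissible triple.
\end{itemize}
We call $s(g_{uv})$ the \emph{position of $v$ at $u$}. A chamber on $uv$ thus has a flag at $u$ and a flag at $v$. By (F2), $g_{uv}$ carries the first to the second.

\medskip\noindent\textbf{The permutation amalgam.}
A gluing is any choice of an origin, a terminus and a bijection between the flags on them. Each gluing has measure $1/q!$, and all closed triples are admissible. The axioms hold with $\tau=1$.

\medskip\noindent\textbf{The amalgam $\mathcal A(\K,R)$.}
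Let $X=X(\K)$, and let $G$ be the type-preserving subgroup of $\PGL_3(\K)$. It is chamber-transitive. It is generated by compact subgroups, so its Haar measure is two-sided. Normalize this measure so that a chamber stabilizer has measure $1$. For a chamber $f$, let $K(f)$ be the compact open subgroup fixing every vertex within distance $R$ of $f$.

Fix a chamber $c=\{x_0,x_1,x_2\}$, with $x_i$ of type $i$. Let $\Lambda_i$ be the residue of $x_i$, so that flags are chambers on $x_i$. Put
\[
E_{ij}=\{g\in G: gx_j\text{ is adjacent to }x_i\},\quad s(g)=gx_j,\quad t(g)=g^{-1}x_i,\quad f^g=g^{-1}f .
\]
The \emph{holonomy} $g_{ij}g_{jk}g_{ki}$ of a closed triple fixes $f_i$. Call the triple admissible if its holonomy lies in $K(f_i)$. This condition is invariant under cyclic shift and reversal, since $gK(f)g^{-1}=K(gf)$.

The set in (A1) is a coset of a chamber stabilizer. The set in (A2) is the coset $(g_{ij}g_{jk})^{-1}K(f_i)$. So the axioms hold, with $\tau$ the measure of $K(c)$. The building $X$ can itself be framed: choose $a_v\in G$ taking the vertex of $c$ of the appropriate type to $v$, and put $g_{uv}=a_u^{-1}a_v$.

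\section{Simple connectedness}

In a complex with a root $o$, the \emph{level} of a vertex is its distance from $o$. An edge is \emph{horizontal} if its ends have the same level. We write $B_n=B_n(o)$.

\begin{theorem}\label{grow}
Let $Y$ be a rooted simply connected framed complex.

\textup{(i)} The neighbours of lower level of a vertex $z\ne o$ form a vertex or an edge $d(z)$. No chamber has three vertices of the same level. Each horizontal edge lies in exactly one chamber whose third vertex has lower level.

\textup{(ii)} The gluings on $B_n$ determine the complex $B_{n+1}$ and the positions of its new vertices at the old ones. The gluings on the new edges result from the following successive choices:
\begin{enumerate}
\item for each new vertex $z$, with $w$ the vertex of least type in $d(z)$, a gluing $g_{wz}$ whose origin is the position of $z$ at $w$;
\item if $d(z)=\{w,w'\}$, a gluing $g_{zw'}$ making the chamber $ww'z$ admissible;
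\item for each new horizontal edge, a gluing making its lower chamber admissible.
\end{enumerate}
Conversely, every sequence of such choices, starting from a single vertex, yields a simply connected framed complex.
\end{theorem}

\begin{proof}
We begin with the converse, and build $B_0\subset B_1\subset\cdots$ with the following properties.
\begin{itemize}
\item All chambers of $B_n$ are admissible, and (F1) holds at the levels below $n$.
\item For $w$ of level $n\ge1$, the lower neighbours form a vertex or an edge $d(w)$.
\item For such $w$, the position map takes the residue of $w$ in $B_n$ isomorphically onto the graph $T(w)$ formed by all flags meeting the positions of $d(w)$.
\end{itemize}
For $n=0$ put $T(o)=\emptyset$. Call the positions in $T(w)$ \emph{occupied} and the others \emph{free}. The girth is at least $6$, so $T(w)$ is an induced subtree, and its leaves are the positions of the horizontal neighbours. For the same reason, a free position is adjacent to at most one occupied position, which is then a leaf.

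For each $w$ of level $n$ and each free position $a$ at $w$, introduce a neighbour $z(w,a)$ of $w$ whose type is the colour of $a$. Suppose that $a$ is adjacent to the position $b$ of a horizontal neighbour $w'$. Then $g_{ww'}$ carries $\{a,b\}$ to a flag $\{a',b'\}$, where $b'$ is the position of $w$ at $w'$. This gluing matches the only flag of $T(w)$ on $b$ with the only flag of $T(w')$ on $b'$, so $a'$ is free. We identify $z(w,a)$ with $z(w',a')$ and add the chamber formed by this vertex and $ww'$. Each pair $(w,a)$ takes part in at most one identification.

Next, for each flag at $w$ with two free ends, join the two corresponding new vertices $z,z'$ and add the chamber $wzz'$. No edge is added twice. Indeed, if $zz'$ also came from $w'\ne w$, then $d(z)=d(z')=\{w,w'\}$, and the positions of $w',z,z'$ at $w$ would form a triangle.

Now make the choices (1)--(3), which is possible by (A1) and (A2). In (2), closedness forces the origin of $g_{w'z}$ to be $a'$. So (F1) holds at level $n$.

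Let $z$ be new and $w\in d(z)$. The edge $wz$ lies in $q+1$ chambers, and by closedness their flags at $z$ are all the flags on the position of $w$. Every chamber on $z$ meets $d(z)$, and each horizontal neighbour of $z$ lies in just one of these chambers. Since $T(z)$ is a tree, the residue of $z$ is mapped isomorphically onto it. This completes the inductive step.

The complex $B_{n+1}$ collapses onto $B_n$: first remove the new horizontal edges with their chambers, and then the new vertices. So $\bigcup B_n$ is simply connected. It satisfies (i) and (ii) by construction.

Finally, let $(Y,o)$ be given. We run the construction together with a map into $Y$. Send $z(w,a)$ to the neighbour in position $a$ of the image of $w$. By (F2) this respects the identifications. Make the choices (1)--(3) by copying the gluings of $Y$. The resulting map $\bigcup B_n\to Y$ is an isomorphism on each residue, so it is a covering. As $Y$ is simply connected, it is an isomorphism.
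\end{proof}

\begin{lemma}\label{loc}
Let $Y,Y'$ be simply connected framed complexes. Suppose a simplicial map $\varphi\colon B_R(u)\to Y'$ is an isomorphism on the residue of each vertex of $B_{R-1}(u)$. Then it is an isomorphism onto $B_R(\varphi u)$.
\end{lemma}

\begin{proof}
Suppose that $\varphi$ maps $B_n(u)$ isomorphically onto $B_n(\varphi u)$, where $n<R$. At each vertex of level $n$ it matches the neighbours outside the ball. In both complexes the next ball is obtained from these neighbours by the rules above, and $\varphi$ respects those rules. So the assertion follows by induction.
\end{proof}

\section{Invariant measures}

Choose the type of the root uniformly. Then make each choice in Theorem \ref{grow} according to the normalized measure on the set of possibilities, independently of the other choices of the same kind at that step. Call the result the \emph{random completion} of the amalgam.

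\begin{theorem}\label{uni}
The random completion of any amalgam is unimodular.
\end{theorem}

\begin{proof}
Let $o'$ be a uniformly chosen neighbour of $o$, and let $n\ge1$. Let $U_n$ be the full subcomplex on the vertices within distance $n$ of $o$ or of $o'$. Then $B_n\subset U_n\subset B_{n+1}$.

A vertex $z$ of level $n+1$ lies in $U_n$ exactly when $d(z)$ contains a vertex within distance $n-1$ of $o'$. Paths of length at most $n-1$ from $o'$ stay in $B_n$, so the set of these $z$ is determined by the gluings on $B_n$. Thus the gluings on $U_n$ are produced by the choices for $B_n$, the choices (1) and (2) for these vertices $z$, and the choices (3) for the edges between them. The other choices have no influence on them.

Among the choices just listed, there is one of kind (1) for each vertex of $U_n$ other than $o$, and it is made from a set of measure $F$. There is one of kind (2) or (3) for each chamber of $U_n$, and it is made from a set of measure $\tau$.

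The \emph{shape} of $U_n$ is the underlying complex with its types, its positions and the ordered pair $(o,o')$. There are finitely many shapes, and they have no nontrivial automorphisms. Let $\Sigma$ be a shape with $v$ vertices and $m$ chambers. Let $L(\Sigma)$ be the set of assignments of gluings to its edges which occur on $U_n$ in some simply connected framed complex. By Theorem \ref{grow}, these are exactly the possible outcomes of our choices with shape $\Sigma$. Hence, on the event that the shape is $\Sigma$, the law of $U_n$ is the product measure on $L(\Sigma)$ multiplied by
\[
\frac13\cdot\frac1{2N}\cdot F^{\,1-v}\tau^{-m}.
\]
Neither $L(\Sigma)$ nor this constant changes when $o$ and $o'$ are exchanged. So $(U_n,o,o')$ and $(U_n,o',o)$ have the same law. The $U_n$ exhaust the complex, and the theorem follows.
\end{proof}

Forgetting the gluings preserves unimodularity. So does conditioning on an event of positive probability which does not depend on the root.

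\section{Automorphisms}

In this section each $\Lambda_i$ is the incidence graph of a plane $\Pi$ of order $q$, and $Y$ is the random completion of the permutation amalgam. It is a unimodular random triangle building. Implied constants depend only on $q$.

We use two standard facts \cite{Ron2,Par}. Any two simplices lie in an apartment, which is a convex copy of the equilateral tessellation of the plane. Two sectors with a common tip, whose first chambers are opposite in its residue, are opposite sectors of some apartment.

Call $z\ne o$ \emph{singular} if $d(z)$ is a vertex, and \emph{regular} otherwise. In an apartment through $o$, the singular vertices are those on the walls through $o$. At a regular vertex, every free position is adjacent to an occupied one. At a singular vertex, exactly $q^2$ free positions are not. Hence there are $2Nq^{2n-2}$ singular vertices of level $n$.

If $w$ is regular, an automorphism of its residue fixing $T(w)$ pointwise is an elation with centre and axis given by $d(w)$. There are at most $q$ such elations, and a nontrivial one fixes no free position. As in the local analysis of \cite{IS}, we consider the kernels of the actions on successive balls.

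\begin{lemma}\label{aut}
The ball $B_r$ has at most $\exp(O(q^{2r}))$ automorphisms fixing $o$.
\end{lemma}

\begin{proof}
Let $K_n$ be the group of automorphisms of $B_r$ fixing $B_n$ pointwise. The order of $K_0/K_1$ is bounded. Let $1\le n<r$, and suppose $\theta\in K_n$ is trivial on the residues of all singular vertices of level $n$.

Let $w$ be regular of level $n$. If $\theta$ is trivial on the residue of a horizontal neighbour $w'$, it fixes the $q$ vertices above $ww'$. These occupy free positions at $w$, so $\theta$ is trivial on the residue of $w$. In an apartment, $w$ is joined to a singular vertex by a horizontal path. Therefore $\theta\in K_{n+1}$.

It follows that $|K_n/K_{n+1}|\le\exp(O(q^{2n}))$. Now multiply over $n$.
\end{proof}

\begin{theorem}\label{triv}
Almost surely $Y$ has no nontrivial automorphism.
\end{theorem}

\begin{proof}
A path from $o$ is described by a word of positions, and there are countably many words. Fix a word of length $D\ge1$ and suppose that it describes a geodesic, ending at $o'$. We show that almost surely no automorphism takes $o'$ to $o$.

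Choose, by a fixed rule, a chamber $C^-$ containing $o'$ and $d(o')$, and a chamber $C$ opposite to it in the residue of $o'$. Then $o$ lies in a sector with tip $o'$ beginning with $C^-$. For $r\ge2$, let $Z$ be the set of vertices at distance $r$ from $o'$ which are interior to a sector with tip $o'$ beginning with $C$. The set $Z$ can be read off from $B_r(o')$. By the fact on opposite sectors, all its vertices have level $D+r$.

A sector has $r-1$ interior vertices at distance $r$ from its tip, each separated from the first chamber by $2r-3$ walls. Counting minimal galleries from $C$ gives
\[
|Z|=(r-1)q^{2r-3}.
\]
Each $w\in Z$ has $2q$ neighbours at distance $r$ from $o'$. Taking an apartment through $o'$ and the edge in question, we see that each of them lies in $Z$ or is singular with respect to $o'$. So $Z$ spans at least $q|Z|-O(q^{2r})$ edges.

Condition on all choices made for $B_{D+r}$ except the choices (3) of the last step. This determines the complex $B_{D+r}$ and all positions in it. In particular it determines $B_r(o')$, $Z$ and $B_{r+1}(o)$. The gluings on the edges spanned by $Z$ are still independent, each being uniform among $q!$ possibilities.

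Suppose an automorphism $\theta$ takes $o'$ to $o$. By Lemma \ref{aut}, there are at most $\exp(O(q^{2r}))$ possibilities for its restriction $B_r(o')\to B_r(o)$. For $w\in Z$ of type $i$, it induces an isomorphism of $\Lambda_i$ onto the residue of $\theta w$, and this residue lies in the known complex $B_{r+1}(o)$. The restriction already prescribes this isomorphism on all flags meeting the edge below $w$ with respect to $o'$. So at most $q$ possibilities remain for each $w$.

These isomorphisms determine $g_{ww'}$ for every edge $ww'$ in $Z$: two flags correspond exactly when they are sent to the same chamber. Hence the conditional probability that $\theta$ exists is at most
\[
\exp(O(q^{2r}))\,q^{|Z|}\,(q!)^{-q|Z|}\le\exp(O(q^{2r}))\,2^{-(r-1)q^{2r-3}}.
\]
This tends to $0$ as $r\to\infty$.

Thus almost surely all automorphisms fix $o$. In a unimodular random graph, a property which almost surely holds at the root almost surely holds at every vertex \cite[Lemma 2.3]{AL}. The theorem follows.
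\end{proof}

Suppose that a rooted building $(Y_0,v)$ had positive probability. Then $Y_0$ has no nontrivial automorphism, so its rootings are pairwise non-isomorphic. By unimodularity, adjacent rootings have equal probability. This is impossible, since $Y_0$ is infinite. Part (A) is proved.

\section{Local characterization}

Now the amalgam is $\mathcal A(\K,R)$. For a vertex $v$ of type $i$ in a framed complex, put $x(v)=x_i$. For a path $\gamma=(v_0,\dots,v_n)$ put
\[
g(\gamma)=g_{v_0v_1}\cdots g_{v_{n-1}v_n},\qquad \delta(\gamma)=g(\gamma)\,x(v_n).
\]
The images under $\delta$ of the initial segments of $\gamma$ form a path in $X$ from $x(v_0)$, the \emph{development} of $\gamma$. The position map followed by $g(\gamma)$ is an isomorphism of the residue of $v_n$ onto that of $\delta(\gamma)$. It takes $v_{n-1}$ to the preceding vertex of the development. So development is a bijection from the paths starting at $v_0$ to the paths starting at $x(v_0)$, and it preserves angles.

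\begin{theorem}\label{balls}
In a simply connected framed complex $Y$, every ball of radius $R$ is isomorphic to a ball of $X$.
\end{theorem}

\begin{proof}
Take any vertex $y$ as the root. We claim that there are vertices $p_v$ of $X$, for $v\in B_R(y)$, such that $p_y=x(y)$ and $p_v=g_{vv'}p_{v'}$ on every edge of $B_R(y)$.

We follow the order of the choices in Theorem \ref{grow}. At a choice (1), put $p_z=g_{zw}p_w$. Then the distance from $p_v$ to $x(v)$ is always at most the level of $v$. At a choice (2) or (3), the new edge $ab$ completes a chamber $wab$, where $w$ has level less than $R$ and the relation is known on $wa$ and $wb$. The holonomy $h=g_{wa}g_{ab}g_{bw}$ lies in $K(f)$ for a chamber $f$ on $x(w)$, so it fixes $p_w$. Therefore
\[
g_{ab}p_b=g_{aw}hp_w=g_{aw}p_w=p_a,
\]
and the claim follows. Consequently $\delta(\gamma)$ is the same for all paths $\gamma$ of length at most $R$ from a given vertex to $y$.

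Now fix $u$. For $y\in B_R(u)$, let $\varphi(y)$ be this common value for paths from $u$ to $y$. Let $y\in B_{R-1}(u)$ and let $\gamma$ be a geodesic from $u$ to $y$. Then $\varphi(y')=g(\gamma)s(g_{yy'})$ for every neighbour $y'$ of $y$. So $\varphi$ is an isomorphism on the residue of $y$. Every simplex of $B_R(u)$ lies in the star of such a vertex, and Lemma \ref{loc} applies.
\end{proof}

It remains to find a completion other than $X$. Call a ray \emph{straight} if its consecutive edges are opposite in the residue of their common vertex. Let $o$ be a vertex of type $0$ in a triangle building. The straight rays from $o$ whose next vertex has type $1$ or $2$ are respectively the points and the lines of the \emph{plane at infinity}. A point and a line are incident when the rays bound a sector with tip $o$. For $X$ this is the projective plane over $\K$ \cite{Ron2}. Choose coordinates so that $x_0$ is the class of the standard lattice, the point $\langle e_1\rangle$ passes through $x_1$, and the line $\langle e_1,e_2\rangle$ passes through $x_2$.

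\begin{theorem}\label{exotic}
Some simply connected framed complex is an exotic building.
\end{theorem}

\begin{proof}
Let $\pi$ be a uniformizer. Let $h$ fix $e_1$ and $e_3$ and take $e_2$ to $e_2+e_3\pi^m$, with $m$ so large that $h\in K(c)$. Construct $Y$ by Theorem \ref{grow} from a root $o$ of type $0$, as follows. For the neighbours $u_1,u_2$ of $o$ in positions $x_1,x_2$, put
\[
g_{ou_1}=g_{ou_2}=1,\qquad g_{u_1u_2}=h.
\]
In every other choice (2) or (3), make the holonomy equal to $1$.

Development from $o$ gives bijections $p\mapsto p'$ and $l\mapsto l'$ from the points and lines at infinity of $Y$ to those of $X$. Call an incident pair $(p,l)$ of $Y$ \emph{special} if the two rays pass through $u_1$ and $u_2$. We claim:
\begin{itemize}
\item[(a)] if $(p,l)$ is incident and not special, then $p'$ lies on $l'$;
\item[(b)] if $(p,l)$ is special, then $p'$ lies on $hl'$.
\end{itemize}

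Let $Q$ be the sector bounded by $p$ and $l$. In case (a), all chambers of $Q$ have trivial holonomy. So development defines a simplicial map $Q\to X$ which is injective on residues. The residues in $Q$ are hexagons or paths of length at most $3$, and those of $X$ have girth $6$. The map is therefore a local isometry for the piecewise Euclidean metrics. It goes from a convex plane region to a CAT(0) space, so it is an isometric embedding \cite[II.4.14]{BH}. Its image is a sector bounded by $p'$ and $l'$.

In case (b), apply the same argument to the convex region $Q\setminus ou_1u_2$, closed along the edge $u_1u_2$, developing from $u_1$. Its two boundary rays develop into rays with ends $p'$ and $hl'$. The region contains a sector with sides parallel to these rays, and (b) follows.

Suppose now that $Y\cong X(\mathbb L)$ for a local field $\mathbb L$. Passing to the opposite field if necessary, we may assume that points correspond to points. Let $(p,l)$ be special. Choose a basis $b_1,b_2,b_3$ of a lattice representing $o$, with $p=\langle b_1\rangle$ and $l=\langle b_1,b_2\rangle$. Take a Desargues configuration of ten distinct points and ten distinct lines, in which $l$ is the axis and $p$ is one of the three points on it.

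Apply to this configuration a high power of $\operatorname{diag}(1,\varpi^{-1},\varpi^{-2})$, where $\varpi$ is a uniformizer of $\mathbb L$. This fixes $p$ and $l$. Afterwards no other point of the configuration has the same reduction modulo $\varpi$ as $p$. Likewise, no other line of the configuration through $p$ has the same reduction as $l$. So $(p,l)$ is the only special pair among its thirty incidences. By (a), the other twenty-nine hold for the developed points and lines, which are again distinct. Desargues' theorem over $\K$ then shows that $p'$ lies on $l'$.

Take $l$ with $l'=\langle e_1,e_2\rangle$. There are infinitely many $p$ for which $(p,l)$ is special. For each of them, $p'$ lies on $l'$ by the above and on $hl'$ by (b). This is absurd, since $hl'\ne l'$.
\end{proof}

We can now prove (B). Let $Y$ be the building of Theorem \ref{exotic}. By local finiteness, some rooted ball $B_n(o)$ of $Y$ is not isomorphic to a rooted ball of $X$. It results from finitely many choices, each made in an open subset of $G$. Origins, termini and bijections of flags depend on the gluings in a locally constant way, so all nearby choices give the same complex $B_n(o)$. Hence the random completion is not isomorphic to $X$ with positive probability. Condition on this event and apply Theorems \ref{uni} and \ref{balls}.

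Finally, suppose the graph of $X$ covered the graph of $Y$. In a building the chambers are exactly the triples of pairwise adjacent vertices, and all residues of $X$ and $Y$ have the same number of edges. So the covering would be an isomorphism on residues, and hence a covering of complexes. It would be an isomorphism, because $Y$ is simply connected. As $R$ is arbitrary, $X$ is not local-to-global rigid. \qed

\section{Applications}

\noindent\textbf{Local-to-global rigidity.}
For $d=2$ the building of $\PGL_d(\K)$ is a regular tree, which is clearly rigid. Combining this with (B) and the results of \cite{ST} quoted in the introduction, we obtain the complete answer in type $\tilde A$.

\begin{theorem}
The building of $\PGL_d(\K)$ is local-to-global rigid if and only if either $d=2$, or $d\ge4$ and $\K$ has characteristic $0$.
\end{theorem}

There are lattices acting regularly on the vertices of $X(\mathbb Q_2)$ and of $X(\mathbb Q_3)$ \cite{CMSZ}. These lattices therefore have Cayley graphs which are not local-to-global rigid.

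\medskip\noindent\textbf{Property (T).}
The measure in (A) is carried by buildings without automorphisms. Change of root is thus a measure-preserving equivalence relation on a diffuse probability space, and each class is the vertex set of a building with residues $\Pi$. Pichot \cite{Pic} extended \.Zuk's criterion to this setting. An ergodic relation of this kind has property (T) if the residues are connected and the first positive eigenvalue of their normalized Laplacian is at least a constant greater than $1/2$. Here that eigenvalue is $1-\sqrt q/(q+1)>1/2$. So every finite projective plane, Desarguesian or not, gives ergodic relations with property (T) whose classes are buildings with that residue.

\medskip\noindent\textbf{Prescribed residues.}
Theorem \ref{uni} uses only the regularity and the girth of the $\Lambda_i$. Let $\Lambda$ be any finite connected regular bipartite graph of valency at least $3$ and girth at least $6$. Then $\Lambda$ is the residue of every vertex in some unimodular random simply connected complex. Deterministic examples, with no invariance property, were constructed in \cite{Wee}. We do not know whether our random complexes are local limits of finite ones.

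\begin{thebibliography}{CMSZ}
\bibitem[AL]{AL} D.~Aldous and R.~Lyons, \emph{Processes on unimodular random networks}, Electron. J. Probab. \textbf{12} (2007), 1454--1508.

\bibitem[BB]{BB} W.~Ballmann and M.~Brin, \emph{Polygonal complexes and combinatorial group theory}, Geom. Dedicata \textbf{50} (1994), 165--191.

\bibitem[BP1]{BP1} S.~Barr\'e and M.~Pichot, \emph{Sur les immeubles triangulaires et leurs automorphismes}, Geom. Dedicata \textbf{130} (2007), 71--91.

\bibitem[BP2]{BP2} \bysame, \emph{Existence d'immeubles triangulaires quasi-p\'eriodiques}, Math. Ann. \textbf{350} (2011), 227--242.

\bibitem[BH]{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CMSZ]{CMSZ} D.~I.~Cartwright, A.~M.~Mantero, T.~Steger and A.~Zappa, \emph{Groups acting simply transitively on the vertices of a building of type $\tilde A_2$}, I, II, Geom. Dedicata \textbf{47} (1993), 143--223.

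\bibitem[Esc]{Esc} A.~Escalier, \emph{Local-to-global rigidity of lattices in $SL_n(\K)$}, Ann. Inst. Fourier \textbf{72} (2022).

\bibitem[Geo]{Geo} A.~Georgakopoulos, \emph{On covers of graphs by Cayley graphs}, European J. Combin. \textbf{64} (2017), 57--65.

\bibitem[IS]{IS} A.~A.~Ivanov and S.~V.~Shpectorov, \emph{The flag-transitive tilde and Petersen-type geometries are all known}, Bull. Amer. Math. Soc. \textbf{31} (1994), 173--184.

\bibitem[Mou]{Mou} F.~R.~Moulton, \emph{A simple non-Desarguesian plane geometry}, Trans. Amer. Math. Soc. \textbf{3} (1902), 192--195.

\bibitem[Par]{Par} A.~Parreau, \emph{Immeubles affines: construction par les normes et \'etude des isom\'etries}, Contemp. Math., vol.~262, 2000, pp.~263--302.

\bibitem[Pic]{Pic} M.~Pichot, \emph{Sur la th\'eorie spectrale des relations d'\'equivalence mesur\'ees}, J. Inst. Math. Jussieu \textbf{6} (2007), 453--500.

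\bibitem[Rad]{Rad} N.~Radu, \emph{A lattice in a residually non-Desarguesian $\tilde A_2$-building}, Bull. London Math. Soc. \textbf{49} (2017), 274--290.

\bibitem[Ron1]{Ron1} M.~A.~Ronan, \emph{A construction of buildings with no rank $3$ residues of spherical type}, Lecture Notes in Math., vol.~1181, Springer, 1986, pp.~242--248.

\bibitem[Ron2]{Ron2} \bysame, \emph{Lectures on buildings}, Academic Press, 1989.

\bibitem[ST]{ST} M.~de~la~Salle and R.~Tessera, \emph{Local-to-global rigidity of Bruhat--Tits buildings}, Illinois J. Math. \textbf{60} (2016), 641--654.

\bibitem[Tit]{Tit} J.~Tits, \emph{A local approach to buildings}, The Geometric Vein, Springer, 1981, pp.~519--547.

\bibitem[Wee]{Wee} G.~M.~Weetman, \emph{A construction of locally homogeneous graphs}, J. London Math. Soc. \textbf{50} (1994), 68--86.
\end{thebibliography}
\end{document}
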